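\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lema}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Conv}{{\rm Conv}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\pf}{\medskip\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\square$\medskip}

\title{Root polytopes and triangulations of planar point sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We show that it is NP-hard to approximate the number of triangulations of $N$ points in general position in the plane, even within a factor $2^{N^{1-\eta}}$, for any fixed $\eta>0$. Nearly uniform sampling of triangulations is also impossible in polynomial time, unless ${\rm RP}={\rm NP}$. Without any complexity assumption, we describe point sets on which the flip walk needs exponentially many steps to mix. One estimate in the proofs reads the triangulations of a corridor between two convex chains as simplices in the cyclohedral triangulation of the type A root polytope. The same triangulation shows that the flip graph of a convex $n$-gon has edge expansion $\Theta(n^{-1/2})$, which closes a logarithmic gap left by Eppstein and Frishberg.
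\end{abstract}

\section{Introduction}

C.L.~Lawson showed in \cite{law} that any two triangulations of a finite set $P$ of points in the plane are connected by a sequence of edge flips. For points in general position the number $\tr(P)$ of triangulations is exponential in $N=|P|$, and this leads to two long-standing questions. Can $\tr(P)$ be computed, or at least estimated, in polynomial time? Do polynomially many random flips produce a nearly uniform triangulation?

\medskip
Alvarez and Seidel \cite{as} computed $\tr(P)$ in time $O(N^22^N)$, and Marx and Miltzow \cite{mm} in time $N^{O(\sqrt N)}$. Coarse approximation algorithms were given in \cite{abrs,kls}. The known hardness results concern inputs which forbid some of the edges. They cover triangulations chosen from a prescribed set of segments \cite{llo,abcr} and triangulations of polygons with holes. For the latter Eppstein \cite{epp} proved $\#$P-completeness, leaving the case of point sets open.

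\smallskip
The flip walk mixes in polynomial time for points in convex position \cite{mrs,mt,ef}, and Alev, Frishberg, Sarantis and Tetali \cite{afst} recently obtained the bound $\widetilde O(N^2)$. Exponential lower bounds are known for lattice triangulations weighted in favor of long edges \cite{cmss}. For the uniform distribution and general point sets, we are aware of neither a polynomial upper bound nor a superpolynomial lower bound.

\bigskip
We answer both questions in the negative, the first one assuming ${\rm P}\ne{\rm NP}$. One counting estimate uses a theorem from the paper \cite{jjz} of Jevti\'c, Jeli\'c and \v Zivaljevi\'c. They interpret the faces of the cyclohedron as noncrossing transport plans between sources and sinks on a circle, and prove that these plans triangulate the boundary of the root polytope. By unimodularity, the number of maximal plans is then a volume. It depends only on how many sources and sinks there are, and it is largest when the two numbers agree.

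\smallskip
We apply this to point sets made of short, flat convex chains. Their triangulations split into corridors, and each corridor is filled by a noncrossing transport plan. Such a set has about $8^N$ triangulations if the lengths of its chains can be balanced along noncrossing corridors, and far fewer otherwise (Proposition~\ref{prop:balance}). A point set cannot forbid an edge, but in this way it can make an edge very unlikely.

\medskip
The first result (Theorem~\ref{thm:slow}) concerns four chains arranged as a pinwheel. The flip graph of this set has edge expansion $O(0.92^N)$. The bottleneck remains even if $N/10$ edges may be replaced in one step.

\medskip
The second and main result (Theorem~\ref{thm:hard}) says that approximating $\tr(P)$ within a factor $2^{N^{1-\eta}}$ is NP-hard, and that sampling is hard as well. In particular, exact counting is NP-hard.

\smallskip
The basic building block in both constructions is the double chain of Garc\'ia, Noy and Tejel \cite{gnt}. The idea of thickening crossing segments into regions with many triangulations, so that the best noncrossing choices dominate the count, was used for polygons in \cite{epp}. What is new here is the control of all other triangulations when no polygon excludes them.

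\medskip
In Section~\ref{sec:convex} the root polytope is used to determine the edge expansion for points in convex position. In Section~\ref{sec:concluding} we discuss the sharpness of the results and some questions which remain open.

\section{Preliminaries}

\subsection{Triangulations and flips}\label{sec:flips}

Let $P\subset\mathbb Q^2$ be a set of $N$ points in {\em general position}, meaning that no three are collinear. A {\em triangulation} of $P$ is a triangulation of $\Conv(P)$ whose vertex set is exactly $P$. A {\em flip} exchanges the diagonals of a convex quadrilateral formed by two adjacent triangles. The {\em flip walk} stays put with probability $1/2$, and otherwise picks a uniformly random edge and flips it if possible. Its stationary distribution is uniform.

\begin{prob}{\rm (see \cite{mm,epp} and \cite{mrs,ef})}
Is there a polynomial time algorithm which computes, or approximates, $\tr(P)$? Is the mixing time of the flip walk bounded by a polynomial in $N$?
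\end{prob}

The {\em edge expansion} of a graph with vertex set $V$ is the minimum of $|\partial S|/|S|$ over $0<|S|\leqslant|V|/2$, where $\partial S$ is the set of edges leaving $S$. Mixing times refer to total variation distance $1/4$. We use the standard bottleneck bound \cite[Section~7.2]{lp}. Suppose that a set $S$ has stationary probability at most $1/2$, and that one step from the stationary distribution conditioned on $S$ leaves $S$ with probability $\Phi$. Then the mixing time is at least $1/(4\Phi)$.

\subsection{Root polytopes and admissible families}

Place the points $1,\dots,n$ on a circle. The half-open arc $[i,j)$, where $i\ne j$, has {\em source} $i$ and {\em sink} $j$. A family of arcs is {\em admissible} if any two of its members are either nested, or disjoint and without a common endpoint. Let $Root_n=\Conv\{e_i-e_j\mid i\neq j\}\subset\mathbb R^n$.

\begin{theorem}{\rm (\cite[Section~3.1 and Theorem~14]{jjz})}\label{thm:jjz}
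Let $n\geqslant3$. The admissible families form the boundary complex of the polytope dual to the $(n-1)$-dimensional cyclohedron $W_n$. Each admissible family $\mathcal T$ is a forest on $[n]$ in which no point is both a source and a sink. The simplices $\Conv\{e_i-e_j\mid[i,j)\in\mathcal T\}$ triangulate the boundary of $Root_n$.
\end{theorem}

This extends a triangulation of Gelfand, Graev and Postnikov \cite{ggp}. Closely related triangulations were found by Ehrenborg, Hetyei and Readdy \cite{ehr} and by Ceballos, Padrol and Sarmiento \cite{cps}.

\begin{cor}\label{cor:volume}
Let $[n]=I\sqcup J$ with $I,J\ne\emptyset$. The number of admissible families of $n-1$ arcs, all leading from $I$ to $J$, is $\binom{n-2}{|I|-1}$, however $I$ and $J$ are interleaved.
\end{cor}

\pf These families are the maximal simplices in the facet $\Conv\{e_i-e_j\mid i\in I,\ j\in J\}$ of $Root_n$. The facet is a product of simplices of dimensions $|I|-1$ and $|J|-1$. Such a product is unimodular and has normalized volume $\binom{n-2}{|I|-1}$, see \cite[Section~6.2]{drs}. \epf

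\section{Chains, corridors and the root polytope}

\subsection{Corridors}

\begin{defin}
A {\em corridor} is an abstract convex polygon with vertices $u_0,\dots,u_a,v_0,\dots,v_b$ in this cyclic order, where $a,b\geqslant0$. The runs $u_0,\dots,u_a$ and $v_0,\dots,v_b$ are its {\em ends}, of lengths $a$ and $b$. Each end is labelled as a {\em front} or a {\em back}. A {\em filling} is a triangulation of the polygon in which no diagonal joins two vertices of the same front.
\end{defin}

If $a=b=0$, the corridor is a segment and has one filling. Put $a'=a$ if the first end is a front and $a'=0$ otherwise, and define $b'$ in the same way. The {\em mass} and the {\em defect} of the corridor are
\[
 m=2a+2b-a'-b',\qquad \delta=|a'-b'|.
\]
Thus a unit of length has mass $1$ on a front and mass $2$ on a back.

\begin{prop}\label{prop:corridor}
A corridor of mass $m>0$ and defect $\delta$ has at most
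\begin{equation}\label{eqn:corridor}
 \binom{m}{(m-\delta)/2}\leqslant 2^m e^{-\delta^2/(2m)}
\end{equation}
fillings. A corridor of defect $0$ has at least $2^m/(m+1)^2$ fillings.
\end{prop}

\pf Order the vertices linearly, as they are listed in the definition. A filling has $2a+2b+1$ edges, sides included. Discard the $a'+b'$ sides which lie within a front, and direct each of the other $m+1$ edges from its earlier endpoint to its later one.

As in \cite{cps}, split each vertex into a sink followed by a source. Delete the copies which no edge can use. These are the sink of $u_0$, the source of $v_b$, all sinks of the first end if it is a front, and all sources of the second end if it is a front. There remain $a+b+1-b'$ sources and $a+b+1-a'$ sinks. We place these $m+2$ points, in their order, on a circle.

Each directed edge becomes an arc from a source to a sink. Since the edges do not cross, two arcs are nested or disjoint. Disjoint arcs have no common endpoint, because no source is a sink. So different fillings give different admissible families of $m+1$ arcs. The numbers of sources and sinks differ by $\delta$, and Corollary~\ref{cor:volume} gives the binomial bound. The inequality in (\ref{eqn:corridor}) is Hoeffding's bound.

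\smallskip
Now let $\delta=0$. If both ends are fronts, the fillings are the shuffles of $a$ triangles based on the first end with $b=a$ triangles based on the second. Their number is $\binom m{m/2}\geqslant2^m/(m+1)$. In the other cases no diagonal is excluded, and the number of fillings is the Catalan number $\binom m{m/2}/(m/2+1)$. \epf

\subsection{Inflating a configuration}

\begin{defin}\label{def:config}
A {\em configuration} is a set $Q\subset\mathbb Q^2$ of $k\geqslant3$ {\em sites} in general position, with an integer {\em length} $n_q\geqslant0$ and a nonzero vector $t_q\in\mathbb Q^2$ for each site $q$. The directed line $q+\mathbb Rt_q$ must contain no other site, and must have sites on both sides if $n_q>0$. The site $q$ {\em sees} the sites to the left of this line. Two sites {\em face} each other if each sees the other.
\end{defin}

Let $t_q^\perp$ be the vector $t_q$ turned counterclockwise through a right angle. The {\em inflation} $P$ of the configuration is the union of the {\em chains} $A_q=\{q_0,\dots,q_{n_q}\}$, where
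\begin{equation}\label{eqn:chain}
 q_i=q+\varepsilon i\,t_q-\varepsilon^2i^2\,t_q^\perp .
\end{equation}
It has $N=L+k$ points, where $L=\sum_qn_q$. We choose $\varepsilon>0$ so that the following statements hold for it and for all smaller positive values.
\begin{enumerate}
\item[(O1)] Three points from three different chains have the same orientation as their sites.
\item[(O2)] If $i<j$ and $x\in A_r$ with $r\ne q$, then $x$ lies strictly to the left of the directed line $q_iq_j$ if $q$ sees $r$, and strictly to the right otherwise.
\item[(O3)] If $i<j<l$, then the triangle $q_iq_jq_l$ is clockwise.
\end{enumerate}
Each orientation is the sign of a polynomial in $\varepsilon$, of degree at most $4$, whose lowest nonzero coefficient has the stated sign. Hence a suitable $\varepsilon$ exists, and $P$ can be computed in time polynomial in $L$ and in the size of the configuration. The set $P$ is in general position.

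\medskip
A {\em scheme} is a triangulation $M$ of $Q$, together with integers $a_{qr},a_{rq}\geqslant0$ for each edge $qr$ of $M$, such that for every site $q$,
\begin{equation}\label{eqn:scheme}
 \sum_{r:\ q\text{ sees }r}a_{qr}\ =\sum_{r:\ q\text{ does not see }r}a_{qr}\ =\ n_q .
\end{equation}
A scheme attaches to each edge $qr$ of $M$ a corridor $K_{qr}$. Its end at $q$ has length $a_{qr}$ and is a front if and only if $q$ sees $r$. Its end at $r$ is defined symmetrically.

\begin{prop}\label{prop:bijection}
The triangulations of $P$ are in bijection with the schemes equipped with a filling of each corridor. A triangulation has an edge between $A_q$ and $A_r$ if and only if $qr$ is an edge of $M$.
\end{prop}

\pf Step~1: We construct a triangulation from a scheme and its fillings.

Turn clockwise around a site $q$, starting from the direction $-t_q$. We meet first the edges of $M$ leading to sites seen by $q$, and then the other edges. At the same time follow the walk $q_0,q_1,\dots,q_{n_q},\dots,q_1,q_0$, making $a_{qr}$ steps when the edge $qr$ is passed. This assigns a run of $A_q$ to each edge at $q$, and a point of $A_q$ to each face of $M$ at $q$, the outer face included.

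If $q$ is a vertex of $\Conv(Q)$ and $n_q>0$, then exactly one of the directions $\pm t_q$ leads into the outer face, and this face receives the endpoint of $A_q$ lying in that direction. By (O1) and (O2), the points received by the outer face are the consecutive vertices of $\Conv(P)$.

Identify the ends of $K_{qr}$ with the two runs assigned to $qr$, each in the order in which it is walked. Take the triangles of all fillings, oriented by the cyclic order of their corridors. For each counterclockwise triangle of $M$, take also the triangle on the three points assigned to it. All these triangles are counterclockwise in the plane. For those coming from $M$ this is (O1). The index increases along a front and decreases along a back, so for triangles meeting both ends of a corridor it is (O2). A triangle contained in one end lies in a back, and (O3) applies.

Add up the oriented boundaries of all the triangles. Each segment $q_iq_{i+1}$ is a side of one front and of one back, with opposite directions. The two remaining sides of a corridor cancel against sides of triangles coming from $M$, unless they border the outer face. The sum is therefore the boundary of $\Conv(P)$. Comparing winding numbers, we see that the triangles cover $\Conv(P)$ exactly once. Every point of $P$ is a vertex of one of them, and $P$ is in general position, so they form a triangulation of $P$.

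\medskip\noindent
Step~2: We recover $M$ from an arbitrary triangulation $T$ of $P$.

Call a triangle of $T$ {\em large} if it meets three different chains. As $\varepsilon$ decreases no orientation changes, so $T$ remains a triangulation. In the limit $\varepsilon\to0$ only the large triangles keep a positive area. Their limits have disjoint interiors and cover $\Conv(Q)$, and by (O1) no site is interior to one of them. So they form a triangulation $M$ of $Q$.

Fix two sites $q$ and $r$. For small $\varepsilon$, the edges of $T$ between $A_q$ and $A_r$ are ordered from left to right by their intersections with the perpendicular bisector of $qr$. A triangle containing one such edge is either large or contains a second one. These edges therefore group into strips of triangles, possibly reduced to a single edge. Each strip is bounded on the left and on the right by a large triangle or by the outer face. An edge of $M$ has just one face on its left. Hence there is exactly one strip if $qr$ is an edge of $M$, and none otherwise.

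\medskip\noindent
Step~3: We recover the numbers $a_{qr}$ and the fillings.

Go through the strips at $q$ in clockwise order. The endpoints in $A_q$ of their edges trace a closed walk. By (O2), the index weakly increases along the strips leading to sites seen by $q$, and weakly decreases along the others.

By (O1)--(O3), no segment between two points of $P$ crosses $q_iq_{i+1}$, so this is an edge of $T$. By (O2) and (O3), the triangle on its left has its third vertex in the chain of a site seen by $q$. The increasing part of the walk is therefore exactly $q_0,q_1,\dots,q_{n_q}$. The decreasing part returns to $q_0$. Each of its steps $q_jq_i$ with $j\geqslant i+2$ cuts off the convex polygon $q_i\dots q_j$, which contains no other point of $P$ and is triangulated by $T$.

Let $a_{qr}$ be the absolute change of the index along the strip of $qr$. Then (\ref{eqn:scheme}) holds, and each strip, together with the polygons cut off by its steps, is a filling of its corridor. Step~1 turns these data into a triangulation contained in $T$, hence equal to $T$. Conversely, Steps~2 and~3 applied to the output of Step~1 return the original data. \epf

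\subsection{Balanced and unbalanced schemes}

Given a scheme, put $f_{qr}=a_{qr}$ if $qr$ is an edge of $M$ and $q$ sees $r$, and put $f_{qr}=0$ otherwise. Then $\sum_rf_{qr}=n_q$, and the defect of $K_{qr}$ is $|f_{qr}-f_{rq}|$. By (\ref{eqn:scheme}), the corridors of every scheme have the same total mass $3L$.

\smallskip
A {\em plan} is a set of pairwise noncrossing segments between facing sites, with non-negative integer loads, such that the loads at each site $q$ add up to $n_q$.

\begin{prop}\label{prop:balance}
Suppose that $L\geqslant1$.
\begin{enumerate}
\item[{\rm(1)}] For $D>0$, at most $8^L(L+2)^{k^2}e^{-D^2/(6L)}$ triangulations of $P$ have a corridor of defect at least $D$.
\item[{\rm(2)}] If there is a plan, then $\tr(P)\geqslant8^L(3L+1)^{-k^2}$.
\end{enumerate}
\end{prop}

\pf There are at most $(L+2)^{k^2}$ schemes, since each $a_{qr}$ is either undefined or one of $0,\dots,L$. To obtain (1), multiply the bounds (\ref{eqn:corridor}) over the corridors of a scheme, using $m\leqslant3L$.

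For (2), extend the segments of the plan to a triangulation $M$ of $Q$. When $q$ sees $r$, let $a_{qr}$ be the load of $qr$, or $0$ if $qr$ is not in the plan. If $n_q>0$, then $M$ has edges at $q$ on both sides of the line $q+\mathbb Rt_q$. Put $a_{qr}=n_q$ for one neighbor $r$ not seen by $q$, and let all remaining numbers be $0$. Every corridor of this scheme has defect $0$. There are at most $k^2/2$ corridors, so the bound follows from Proposition~\ref{prop:corridor}. \epf

\begin{remark}{\rm
On a circle, Theorem~\ref{thm:jjz} says that any supplies and demands with equal totals can be matched by a noncrossing plan. For sites which must face each other this fails, and the next two sections exploit the failure.}
\end{remark}

\section{Triangulations of point sets I: random flips}

Let $q^0=(1,0)$ and $t_{q^0}=(2,1)$. Obtain the sites $q^1,q^2,q^3$ and their vectors by successive counterclockwise quarter turns about the origin. With indices taken modulo $4$, the site $q^i$ sees $q^{i+1}$ and $q^{i+2}$, but not $q^{i+3}$. So the only facing pairs are the two diagonals of the square, and these cross. Give each site the length $n$, and let $P_n$ be the inflation (Figure~\ref{fig:pinwheel}). It has $N=4n+4$ points.

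\begin{figure}[htb]
\centering
\begin{tikzpicture}[scale=2.1]
\foreach \r in {0,90,180,270}{
 \begin{scope}[rotate=\r]
  \draw[gray] (1.254,.091)--(-.091,1.254) (1,0)--(0,1);
  \draw[thick] (1,0)--(1.082,.037)--(1.166,.067)--(1.254,.091);
  \foreach \x/\y in {1/0,1.082/.037,1.166/.067,1.254/.091}
    {\fill (\x,\y) circle(.017);}
 \end{scope}}
\draw[dashed] (1,0)--(-1,0);
\end{tikzpicture}
\caption{The set $P_3$ and the scheme which forms the bottleneck.}
\label{fig:pinwheel}
\end{figure}

\begin{theorem}\label{thm:slow}
The flip graph of $P_n$ has edge expansion at most
\[
 (2n+1)^5\left(\frac{729}{1024}\right)^n=O(0.92^N).
\]
The flip walk on $P_n$ has mixing time $2^{\Omega(N)}$. The same lower bound holds for every Markov chain on the triangulations of $P_n$ which preserves the uniform distribution and replaces at most $N/10$ edges in a step.
\end{theorem}

\pf Let $S$ be the set of triangulations for which $M$ contains the diagonal $q^0q^2$. A quarter turn exchanges $S$ with its complement, so $S$ contains half of all triangulations.

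A scheme with this diagonal is determined by the lengths $a,b\in\{0,\dots,n\}$ of the two fronts of the diagonal corridor. Each of the four other corridors has a back of length $n$. Their fronts have lengths $n-a$, $n$, $n-b$ and $n$. Let $c(x)$ be the number of fillings of a corridor with a front of length $x$ and a back of length $n$. By Proposition~\ref{prop:bijection}, the scheme accounts for
\[
 Z(a,b)=\binom{a+b}a\,c(n-a)\,c(n-b)\,c(n)^2
\]
triangulations. Proposition~\ref{prop:corridor} gives $c(x)\leqslant\binom{2n+x}n\leqslant\binom{3n}n\leqslant(27/4)^n$ for $x\leqslant n$. Moreover $c(0)=\binom{2n}n/(n+1)$ and $\binom{2n}n\geqslant4^n/(2n+1)$. Hence,
\begin{equation}\label{eqn:ratio}
 \frac{Z(a,b)}{|S|}\leqslant\frac{Z(a,b)}{Z(n,n)}\leqslant2^{a+b}(2n+1)^5\left(\frac{729}{1024}\right)^n .
\end{equation}

These triangulations have $a+b+1$ edges between the chains of $q^0$ and $q^2$, and a step which leaves $S$ must remove all of them. A flip can do so only if $a=b=0$, and then in at most one way. This proves the bound on the expansion.

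A step which replaces at most $N/10$ edges can leave $S$ only if $a+b<N/10$. Summing (\ref{eqn:ratio}) over these pairs gives $\Phi\leqslant N^72^{N/10}(729/1024)^n$. This is exponentially small, since $2^{2/5}\cdot729/1024<0.94$. The bottleneck bound of Section~\ref{sec:flips} completes the proof. \epf

\section{Triangulations of point sets II: counting}

\begin{theorem}\label{thm:hard}
For every fixed $\eta\in(0,1)$ it is NP-hard to approximate $\tr(P)$ within a factor $2^{N^{1-\eta}}$, where $P\subset\mathbb Q^2$ is a set of $N$ points in general position. Moreover, if a randomized polynomial time algorithm samples triangulations of every such $P$ within total variation distance $1/2$ of the uniform distribution, then ${\rm RP}={\rm NP}$.
\end{theorem}

The proof occupies the next three subsections. We first encode a Boolean formula as a choice of noncrossing segments. We then add facing pairs of long chains, which make all unwanted segments unlikely.

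\smallskip
A bounded number of parameters will be chosen {\em small}. Each of them has to preserve polynomially many open conditions on the rational data already constructed, such as the crossing or the disjointness of two segments. These conditions have bounded degree, so a value with polynomially many bits is sufficient. To {\em perturb} a list of points means to move the $i$-th point by $(\theta i,\theta i^2)$, with $\theta>0$ small. Orientation determinants and differences of heights are nonzero polynomials in $\theta$. The perturbed points are therefore in general position and have distinct heights.

\subsection{Choosing noncrossing segments}

We reduce from {\em planar monotone rectilinear $3$-SAT}, which is NP-complete by a theorem of de Berg and Khosravi \cite{bk}. An instance is a conjunction of clauses with at most three literals, each clause entirely positive or entirely negative. It comes with a crossing-free drawing. The variables are disjoint intervals of a line, the positive clauses lie on one side of the line and the negative clauses on the other, and each clause is joined to its variables by legs perpendicular to the line.

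\smallskip
The following lemma turns an instance into a problem of compatible representatives, in the sense of Knuth and Raghunathan \cite{kr}.

\begin{lema}\label{lema:choice}
From an instance one can compute in polynomial time disjoint sets $X,Y\subset\mathbb Q^2$ and a set $E$ of segments with the following properties.
\begin{enumerate}
\item[{\rm(1)}] The points of $X\cup Y$ are in general position and have distinct heights.
\item[{\rm(2)}] Each segment of $E$ leads from a point of $X$ to a higher point of $Y$. Each point of $Y$ lies on exactly one segment of $E$.
\item[{\rm(3)}] The formula is satisfiable if and only if one can choose a segment of $E$ at each point of $X$ so that no two chosen segments cross.
\end{enumerate}
\end{lema}

\pf Call the feet of the legs {\em ports}. We may assume that they are distinct and that each variable has a port. Number them $1,\dots,p$ along the line. The ports of a variable are consecutive. For two clauses of the same sign, either all ports of one precede all ports of the other, or all ports of one lie between two consecutive ports of the other.

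Put the port $i$ at $(0,i)$, as a point of $Y$. For a clause with least port $\alpha$ and greatest port $\beta$, put a point of $X$ at $(\pm(2p)^{\beta-\alpha},\alpha)$, using the sign of the clause, and join it to the ports of the clause.

Segments of different clauses are disjoint. This is clear if the signs differ or if the intervals $[\alpha,\beta]$ are disjoint. Otherwise the ports of one clause $C'$ lie between consecutive ports $i<j$ of the other clause $C$. The point of $C'$ is then at least $2p$ times closer to the vertical axis than the point of $C$. Within that distance of the axis, each segment of $C$ stays within $1/2$ of the height of its port. The segments of $C'$ have heights in $[i+1,j-1]$, so they avoid those of $C$.

For a variable with ports $\alpha,\dots,\beta$, put a point of $X$ at $(0,\alpha-\frac13)$. Join it by two {\em arms} to new points $(\pm\frac1{10p},\beta+\frac13)$ of $Y$. Arms of different variables are disjoint. In the strip $|x|\leqslant\frac1{10p}$, a segment of a clause stays within $\frac1{10}$ of the height of its port. Hence the right arm crosses the segments which join positive clauses to ports of this variable, and is disjoint from all other segments of clauses. The same holds for the left arm and the negative clauses.

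Read the choice of the left arm as `true' and the choice of the right arm as `false'. A segment of a clause avoids all chosen arms if and only if its literal is true. This proves (3).

Finally apply the map $(x,y)\mapsto(x,y-|x|)$. It is affine on each side of the axis, so it preserves our segments and their crossings. Afterwards every segment leads upward from $X$ to $Y$. A perturbation gives (1). \epf

\subsection{Walls}

Call a segment {\em forbidden} if it leads from a point of $X$ to a higher point of $Y$ and does not belong to $E$. On each forbidden segment mark an interior point which lies on no segment of $E$. Choose the marks so that their heights differ from each other and from the heights in $X\cup Y$. Only polynomially many positions are excluded each time, so one of polynomially many equally spaced points will do.

For each $y\in Y$, mark also a point $y^*$ which is lower than $y$, at a small distance from it, and not on the line of the segment of $E$ through $y$. All heights remain distinct. The segments $yy^*$ are pairwise disjoint, avoid the other marks, and meet the segments of $E$ only at the points $y$.

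Now replace each mark by a much smaller horizontal segment centered at it, called a {\em wall}. The wall centered at $y^*$ is the {\em wall of $y$}. We have the following properties.
\begin{enumerate}
\item[(W1)] Every forbidden segment is crossed by a wall.
\item[(W2)] The walls, and the segments from each $y\in Y$ to the two endpoints of its wall, cross neither each other nor the segments of $E$.
\end{enumerate}

The sites of our configuration are the points of $X\cup Y$, the endpoints of the walls, and two auxiliary points, one higher and one lower than all the rest. Their vectors $t_q$ and their {\em weights} $w_q$ are given in the following table, where $\sigma>0$ is small.
\[
\begin{array}{l|c|c}
 \text{site }q & t_q & w_q\\ \hline
 \text{point of }X & (1,0) & 2\\
 \text{point of }Y & (-1,0) & 2\\
 \text{left endpoint of a wall} & (1,-\sigma) & 2|Y|+1\\
 \text{right endpoint of a wall} & (1,\sigma) & 2|Y|+1\\
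 \text{auxiliary point} & (1,0) & 0
\end{array}
\]
This gives a third property.
\begin{enumerate}
\item[(W3)] The two endpoints of a wall face each other. Apart from these pairs, a point of $Y$ sees exactly the lower sites, and any other site sees exactly the higher sites.
\end{enumerate}
We perturb the sites once more, keeping (W1)--(W3), and put $n_q=nw_q$ for a positive integer $n$. The result is a configuration in the sense of Definition~\ref{def:config}, since the auxiliary points lie on opposite sides of the line of every other site. As before, $k$ is the number of sites.

\begin{lema}\label{lema:plan}
If the formula is satisfiable, then the configuration has a plan.
\end{lema}

\pf Take a noncrossing choice as in Lemma~\ref{lema:choice}, and give each chosen segment the load $2n$. Join each unused point $y\in Y$ to both endpoints of its wall, with load $n$ on each segment, and give this wall the load $2n|Y|$. Give every other wall the load $n(2|Y|+1)$. The loads at each site $q$ add up to $nw_q$. The segments join facing sites by (W3), and they do not cross by (W2). \epf

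\begin{lema}\label{lema:sound}
If all corridors of a scheme have defect less than $n/k$, then $M$ contains a segment of $E$ at each point of $X$. In particular the formula is satisfiable.
\end{lema}

\pf For a site $q$, let $R_q$ be the set of its neighbors in $M$ which face $q$ and have positive weight. If $r\notin R_q$, then one of the numbers $f_{qr}$, $f_{rq}$ is zero, so $f_{qr}<n/k$. If $r\in R_q$, then $f_{qr}<f_{rq}+n/k\leqslant nw_r+n/k$. Summing over $r$ gives $nw_q<n+n\sum_{r\in R_q}w_r$. The weights are integers, so
\begin{equation}\label{eqn:hall}
 w_q\leqslant\sum_{r\in R_q}w_r .
\end{equation}

Let $q$ be an endpoint of a wall. By (W3), the set $R_q$ contains only points of $Y$ and possibly the other endpoint. The total weight of $Y$ is $2|Y|<w_q$, so by (\ref{eqn:hall}) the other endpoint does belong to $R_q$. Thus every wall is an edge of $M$. By (W1), no forbidden segment is an edge of $M$.

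Now let $q\in X$. The set $R_q$ is nonempty by (\ref{eqn:hall}), and by (W3) it consists of higher points of $Y$. An edge of $M$ from $q$ to $R_q$ is not forbidden, so it belongs to $E$. Edges of $M$ do not cross, and Lemma~\ref{lema:choice} applies. \epf

\subsection{Proof of Theorem~\ref{thm:hard}}

Let $w=\sum_qw_q$. Then $k\leqslant w$, and $w$ is polynomial in the size of the formula. We may assume that $w$ exceeds any given constant, since formulas of bounded size can be solved directly. Fix an integer $s\geqslant\max\{6,5/\eta\}$ and put $n=w^s$. The inflation $P$ can be computed in polynomial time, and
\[
 L=w^{s+1},\qquad N\leqslant2w^{s+1},\qquad N^{1-\eta}\leqslant2w^{s-4}.
\]
Put $B=8^L(3L+1)^{-k^2}$ and $F=2^{2w^{s-4}}$, so that $F\geqslant2^{N^{1-\eta}}$.

Call a triangulation of $P$ {\em bad} if it has a corridor of defect at least $n/k$. By Proposition~\ref{prop:balance}(1), the number of bad triangulations is at most
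\begin{equation}\label{eqn:bad}
 B\,(3L+1)^{2w^2}\exp\left(-\frac{w^{s-3}}6\right)<\frac B{F^2}.
\end{equation}
The last inequality holds for large $w$, because $w^{s-3}$ dominates both $w^2\log w$ and $w^{s-4}$.

If the formula is satisfiable, then $\tr(P)\geqslant B$ by Lemma~\ref{lema:plan} and Proposition~\ref{prop:balance}(2). If it is not, then every triangulation is bad by Lemma~\ref{lema:sound}, and $\tr(P)<B/F^2$. An estimate of $\tr(P)$ within a factor $F$ is at least $B/F$ in the first case and less than $B/F$ in the second. This proves the first assertion.

\smallskip
For the second, draw a sample and read off $M$. Accept the formula if $M$ contains a segment of $E$ at each point of $X$. An unsatisfiable formula is never accepted. For a satisfiable formula, (\ref{eqn:bad}) shows that fewer than a quarter of all triangulations are bad. By Lemma~\ref{lema:sound}, it is then accepted with probability at least $1/4$. Hence ${\rm RP}={\rm NP}$. \epf

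\section{Points in convex position}\label{sec:convex}

Eppstein and Frishberg \cite{ef} proved that the edge expansion of the flip graph of a convex $n$-gon is $\Omega(1/(\sqrt n\log n))$ and $O(1/\sqrt n)$. Chang, Defant and Frishberg \cite{cdf} obtained bounds for the cyclohedron which are also tight up to logarithmic factors. Theorem~\ref{thm:jjz} turns the question into an isoperimetric problem, much as Karzanov and Khachiyan \cite{kk} did for linear extensions.

\begin{theorem}\label{thm:convex}
The graph of the cyclohedron $W_n$ and the flip graph of a convex $n$-gon both have edge expansion $\Theta(n^{-1/2})$.
\end{theorem}

\pf Let $\mu$ be the probability measure on $H=\{x\in\mathbb R^n\mid\sum_ix_i=0\}$ with density proportional to $e^{-\|x\|_1}$. Barthe and Milman \cite[Theorem~1.6]{bm} proved that its spectral gap is bounded below by a positive constant independent of $n$. Since $\mu$ is log-concave, the Buser--Ledoux inequality (see \cite{mil}) gives an absolute constant $c>0$ such that
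\begin{equation}\label{eqn:cheeger}
 \mu^+(A)\geqslant c\,\mu(A)\quad\text{whenever }\mu(A)\leqslant1/2 .
\end{equation}
Here $\mu^+$ denotes the Euclidean boundary measure.

By Theorem~\ref{thm:jjz}, the maximal admissible families span the cones of a complete fan in $H$, whose adjacency graph is the graph of $W_n$. Write a point of such a cone as $x=\sum\lambda_{ij}(e_i-e_j)$. No source is a sink, so $\|x\|_1=2\sum\lambda_{ij}$. The family is a spanning tree, so its roots are a basis of the root lattice. Consequently all cones have the same measure $v$, and within a cone the coefficients $\lambda_{ij}$ are independent exponential variables of rate $2$.

Remove the arc $[i,j)$ from the tree, and let $U$ be the component containing $i$. Then $\lambda_{ij}=\sum_{l\in U}x_l$, and the gradient of this function in $H$ has length at most $\sqrt n/2$. The facet $\lambda_{ij}=0$ of the cone therefore has boundary measure $2v|\nabla\lambda_{ij}|\leqslant v\sqrt n$. Apply (\ref{eqn:cheeger}) to the union of a set $S$ of at most half of the cones. We obtain $\sqrt n\,|\partial S|\geqslant c|S|$, which is the lower bound for $W_n$.

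\smallskip
In view of the upper bound in \cite{ef}, it remains to show that the expansion for the $n$-gon is at least that of $W_n$. The graph of $W_n$ is the flip graph of centrally symmetric triangulations of a $2n$-gon \cite{sim}. Such a triangulation has one diameter $\{i,i+n\}$, which carries a triangle $\{i,j,i+n\}$. Reducing the labels modulo $n$ collapses this triangle, and leaves a triangulation of the $n$-gon with a marked directed edge $(i,j)$. This correspondence is a bijection, so each triangulation of the $n$-gon has $4n-6$ preimages.

Flipping a side of the collapsed triangle changes only the mark. Every other flip keeps the mark and is a flip in the $n$-gon. So at most $4n-6$ edges of $W_n$ lie over each edge of the flip graph. The preimage $S'$ of a set $S$ of triangulations thus satisfies $|\partial S'|/|S'|\leqslant|\partial S|/|S|$. \epf

\section{Concluding remarks}\label{sec:concluding}

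\subsection{Another approach to corridors}

The numbers of fillings are binomial, ballot or Catalan numbers, according as the corridor has two fronts, one, or none. Proposition~\ref{prop:corridor} can therefore also be checked case by case, with the methods for convex and reflex chains developed in \cite{hn,gnt,rw}. The root polytope explains why the three cases have a common form, in which only the mass and the defect matter.

\subsection{The approximation factor}

Karpinski, Lingas and Sledneu \cite{kls} approximate $\tr(P)$ within a factor $2^{\gamma N}$ in quasi-polynomial time, for every fixed $\gamma>0$. So the factor in Theorem~\ref{thm:hard} cannot be raised to $2^{\gamma N}$, unless every problem in NP has a quasi-polynomial algorithm.

\subsection{Open questions}

Theorem~\ref{thm:hard} shows that computing $\tr(P)$ is NP-hard. It does not show that the problem is $\#$P-complete. In our reduction different satisfying assignments may contribute different numbers of triangulations, and we control only their exponential order.

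\smallskip
Our point sets are very unevenly distributed. Theorem~\ref{thm:slow} therefore leaves open the mixing time of the unweighted flip walk on the $n\times n$ grid, discussed in \cite{cmss,ef}.

\end{document}
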